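\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\vep{\varepsilon}
\def\pa{\partial}
\def\na{\nabla}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\D{\mathcal{D}}
\def\cL{\mathcal{L}}
\def\T{\mathcal{T}}
\def\X{\mathcal{X}}
\def\Y{\mathcal{Y}}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\DIV}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Span}{span}

\begin{document}

\title[Higher Regularity of Branch Sets]{Higher Regularity of the Branch Set of Multivalued Harmonic Functions}
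\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $Q$, the branch set of a Dirichlet minimizing $Q$-valued function is a smooth submanifold of codimension two on a relatively open and dense subset. We obtain the same conclusion for $\Z/2$ harmonic spinors on smooth Riemannian manifolds.
\end{abstract}
\maketitle

\section{Introduction and Main Results}

This paper concerns the set along which a multivalued harmonic function branches. We approximate such a function, to every order, by polynomials times fractional powers of a complex defining function. The scheme comes from the higher order boundary Harnack estimates in slit domains of De Silva and Savin \cite{DS2} and of Jhaveri and Neumayer \cite{JN}. It shows that the branch set is $C^\infty$ on an open and dense subset, regardless of the number of sheets.

\subsection{Multivalued Harmonic Functions.}
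Let $U\subset\R^n$ be open, and let $\A_Q(\R^m)$ be the space of unordered $Q$-tuples of points in $\R^m$. A function $u=\sum_i[\![u_i]\!]\in W^{1,2}(U;\A_Q(\R^m))$ is {\it Dir-minimizing} if it minimizes $\int\sum_i|\na u_i|^2$ under compactly supported perturbations. Almgren \cite{Alm} introduced these functions as the linear model for an area-minimizing current near a plane with multiplicity; see also \cite{DLS}. The {\it branch set} $\Sigma$ consists of the points near which $u$ is not a sum of $Q$ single-valued harmonic functions. It is closed and has dimension at most $n-2$.

Similar objects arise as limits in gauge theory \cite{Ta}. Let $(M,g)$ be a connected Riemannian manifold, and let $D$ be a Dirac-type operator on a Euclidean vector bundle $\mathbb S$. That is, in local orthonormal frames,
\[
D=\Gamma^i\pa_i+V,\qquad (\Gamma^i)^T=-\Gamma^i,\qquad \Gamma^i\Gamma^j+\Gamma^j\Gamma^i=-2g^{ij},
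\]
with smooth coefficients. A {\it $\Z/2$ harmonic spinor} is a locally H\"older continuous section $\psi\not\equiv0$ of $\mathbb S/\{\pm1\}$ that is locally $\pm$ a solution of $D\psi=0$ on $\{\psi\ne0\}$ and has $|\na\psi|\in L^2_{\rm loc}$. Taking $D=d+d^*$ gives $\Z/2$ harmonic forms. The branch set $\Sigma$ consists of the points near which $\psi$ is not $\pm$ a smooth solution. The {\it frequency} at a point is the order of vanishing there (see Section~\ref{sec: prelim}).

\subsection{Main Results and Current Literature.}
Throughout, $n\ge3$. Our first theorem is the following.

\begin{theorem}\label{thm: main}
Let $Q,m\ge1$, and let $u:U\subset\R^n\to\A_Q(\R^m)$ be Dir-minimizing. Then a relatively open and dense subset of the branch set of $u$ is an embedded $C^\infty$ submanifold of dimension $n-2$.
\end{theorem}

Off $\Sigma$, the points where distinct sheets meet form a real analytic set. So the whole singular set of $u$ is also a smooth submanifold, of possibly varying dimension, on an open and dense subset. An exceptional set must be allowed, as the minimizer $\sum_{\zeta^Q=z_1z_2}[\![\zeta]\!]$ on $\C^2$ shows.

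Our argument tolerates variable coefficients, and it gives a second theorem.

\begin{theorem}\label{thm: spinor}
Let $\psi$ be a $\Z/2$ harmonic spinor on a smooth Riemannian $n$-manifold. The points at which the restriction of the frequency to $\Sigma$ is continuous form a relatively open and dense subset of $\Sigma$. This subset is an embedded $C^\infty$ submanifold of dimension $n-2$, on which the frequency takes values in $\{\frac12,\frac32,\dots\}$. It contains every branch point of frequency $\frac12$.
\end{theorem}

For general $Q$, the singular set of a minimizer is countably rectifiable, by De Lellis, Marchese, Spadaro, and Valtorta \cite{DMSV} and by Krummel and Wickramasekera \cite{KW2}. The latter also prove that blowups are unique almost everywhere; for area-minimizing currents, see \cite{KW3,KW4}. The closest result to Theorem~\ref{thm: main} is Krummel's \cite{Kr}. Building on \cite{KW1}, he shows by a partial Legendre transform that, when $Q=2$, the branch set is real analytic on an open and dense subset. Stanbury \cite{St} has extended this to two-valued $C^1$ harmonic functions. To our knowledge, Theorem~\ref{thm: main} is new for every $Q\ge3$.

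For spinors in dimensions three and four, Taubes \cite{Ta} proved that $\Sigma$ is a differentiable submanifold on an open and dense subset, and Zhang \cite{Zh} proved rectifiability in dimension four. Recently, Li, Parise, and Zhang \cite{LPZ} showed that $\Sigma$ is smooth near every point of frequency $\frac12$, and analytic there for analytic data. Theorem~\ref{thm: spinor} recovers their smoothness statement and covers all the higher half-integer frequencies, which are needed to reach a dense subset. We do not address analyticity or the measure of the exceptional set.

Let us describe the link with slit domains. A harmonic function that is even across a slit and vanishes on it continues, by odd reflection, to a two-valued function branched along the edge of the slit. In \cite{DS2,JN}, the quotient of two solutions is approximated by polynomials. This is done by perturbing off a flat problem, which \cite{JN} solves by an expansion in homogeneous solutions. Derivatives of the edge are boundary values of such quotients, and smoothness of the edge follows.

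Here the flat solution is $\RE(cz^\a)$, with $z$ a complex coordinate normal to $\Sigma$ and $\a$ rational. A displacement of $\Sigma$ appears as the coefficient of $z^{\a-1}$, that is, as the boundary value of a quotient by the normal derivative. When $\a<1$, this quotient is governed by the operator $L_a=\DIV(|z|^a\na\,\cdot\,)$ of \cite{CS,JN} with $a=2\a-1$.

Three new difficulties appear. First, there is no maximum principle, and $\Sigma$ is not known to be a manifold at the outset. We include the Taylor polynomial of $\Sigma$ among the unknown coefficients. Since the problem can be overdetermined, we work with best approximations and do not ask them to solve the equation. Second, when $Q\ge3$, the leading term of $u$ need not branch at all: consider the sheets $z^2\pm z^{5/2}$ and $-2z^2$. A topological argument allows us to remove the part that does not branch. Third, when $\a\le\frac12$, we have to use stationarity across $\Sigma$. It couples all the exponents between $\a$ and $1-\a$, and it linearizes to a Neumann condition for $L_a$.

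Several of our tools are borrowed. The frequency function is Almgren's, with lower order terms handled as in \cite{GL}. Linearization around a cylindrical solution goes back to Simon \cite{Si1} and is the basis of \cite{KW1,KW2}. Polynomial approximation of a thin free boundary appears in \cite{DS1}. Blowing up at a nearly worst point and scale, after subtracting a best approximation, follows \cite{Si2,RS}.

\subsection{Organization}
Section~\ref{sec: prelim} introduces a class of solutions containing both examples. In Section~\ref{sec: approx}, we state the approximation estimate and reduce it to a flat problem. We prove it at lowest order in Section~\ref{sec: low} and at higher order in Section~\ref{sec: high}. Section~\ref{sec: flat} treats the flat problem, and Section~\ref{sec: proofs} contains the proofs of Theorems~\ref{thm: main} and \ref{thm: spinor}. Two preliminary lemmas are proved in the Appendix.

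\section{Preliminaries}\label{sec: prelim}

\subsection{Notation and Terminology}
Orthonormal coordinates are written $x=(x',z)\in\R^{n-2}\times\C$, with $z=te^{i\phi}$, and $L:=\{z=0\}$. The dot product is extended bilinearly to complex vectors. Polynomials have complex coefficients and may depend on $x'$, $z$, and $\bar z$.

Let $g$ be a smooth metric on a connected open set $U\subset\R^n$, and let
\[
\cL:=\Delta_g-b^i\pa_i-b^0,
\]
where $b^i$ and $b^0$ are smooth real $K\times K$ matrices. Let $\Sigma\subset U$ be closed, let $d:=\dist(\cdot,\Sigma)$, and let $\X\to U\setminus\Sigma$ be a covering with boundedly many sheets. For a function $u$ on $\X$, quadratic expressions such as $|u|^2$ and
\[
T(u):=2\,du\otimes du-|\na u|^2g
\]
are averaged over the fibers and set equal to zero on $\Sigma$.

\begin{definition}\label{def: stat}
A smooth function $u:\X\to\R^K$, not identically zero, is a {\it stationary solution} if $\cL u=0$ and the following hold.
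\begin{itemize}
\item[(i)] $|\na u|\in L^2_{\rm loc}(U)$, and $|u|\le Cd^{\vep}$ locally, for some $\vep>0$.
\item[(ii)] $\DIV_gT(u)=2\,du\cdot\Delta_gu$ in the sense of distributions in all of $U$.
\end{itemize}
\end{definition}

The identity in (ii) is automatic off $\Sigma$, and its right-hand side is bounded by $C(|\na u|^2+|u|^2)$.

Set $S(q,r):=\sup_{B_r(q)}|u|$. Given $p\in\Sigma$, a statement holds {\it for $(q,r)$ near $(p,0)$} if it holds whenever $q\in\Sigma$ and $|q-p|+r$ is small. We call $p$ {\it flat} if, as $(q,r)\to(p,0)$, the set $\Sigma\cap B_r(q)$ lies within distance $o(r)$ of an $(n-2)$-plane through $q$. This condition is one-sided: it allows $\Sigma$ to have holes.

\subsection{Basic Properties of Stationary Solutions}
Using geodesic balls, define
\[
H(q,r):=\int_{\pa B_r(q)}|u|^2,\qquad N(q,r):=\frac r{H(q,r)}\int_{B_r(q)}\big(|\na u|^2+u\cdot\Delta_gu\big).
\]

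\begin{lemma}\label{lem: freq}
We have $\Delta_g|u|^2\ge|\na u|^2-C|u|^2$ in $U$. For small $r$, locally uniformly in $q$, we have $H>0$, $1+N\geq\frac12$, and
\begin{equation}\label{eqn: freq}
\pa_r\log(r^{1-n}H)=\frac{2N}r+O(r),\qquad
\pa_rN\ge\frac1{rH}\int_{\pa B_r(q)}|r\pa_ru-Nu|^2-C(1+N).
\end{equation}
\end{lemma}

The proof is in the Appendix. It follows that the {\it frequency} $N(q):=N(q,0^+)$ exists, is upper semicontinuous, and is positive on $\Sigma$. By Baire's theorem, the points at which $N|_\Sigma$ is continuous form a residual subset of $\Sigma$. We call them {\it points of continuity}.

Fix such a point $p$, set $\a:=N(p)$, and choose coordinates in which $g(p)$ is Euclidean. A {\it blowup sequence} is a sequence
\[
u_j(x):=\frac{u(p_j+r_jx)}{S(p_j,r_j)},\qquad p_j\in\Sigma,\quad(p_j,r_j)\to(p,0).
\]
Objects associated with $u_j$ carry the index $j$. We pass to subsequences without comment.

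\begin{lemma}\label{lem: blowup}
For $(q,r)$ near $(p,0)$ and $\rho\le r$,
\begin{equation}\label{eqn: growth}
C^{-1}(\rho/r)^{2\a}\le S(q,\rho)/S(q,r)\le C(\rho/r)^{3\a/4}.
\end{equation}
Along a blowup sequence, the energies are locally bounded, $\Sigma_j$ converges locally in the Hausdorff sense to a closed set $\Sigma_\infty\ni0$, and $u_j$ converges smoothly to a harmonic function $u_\infty\not\equiv0$ on a covering of $\R^n\setminus\Sigma_\infty$. Moreover, $|u_j|\to|u_\infty|$ locally uniformly in $\R^n$, and
\begin{equation}\label{eqn: homog}
x\cdot\na u_\infty=\a u_\infty,\qquad\pa_eu_\infty=0\quad\forall e\in\Span\Sigma_\infty.
\end{equation}
In particular, $|u_\infty|$ vanishes on $\Span\Sigma_\infty$.
\end{lemma}

\begin{proof}
The function $e^{Cr}(1+N(q,r))$ is nondecreasing in $r$ and continuous in $q$. Since $p$ is a point of continuity, $N(q,r)\to\a$ as $(q,r)\to(p,0)$. By \eqref{eqn: freq} and the local boundedness of subsolutions, $S(q,r)^2$ is comparable to $r^{1-n}H(q,r)$, and \eqref{eqn: growth} follows. The subsolution inequality also bounds the energies.

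By \eqref{eqn: growth} and interior estimates, $|u_j|+d_j|\na u_j|\le C_Rd_j^{3\a/4}$ in $B_R$. A smooth compact domain has finitely many coverings of a given degree. So we obtain the stated convergence, and $\sup_{B_1}|u_\infty|=1$.

Now integrate the inequality in \eqref{eqn: freq} over $r\in(r_j/R,Rr_j)$, with centers whose rescalings converge to a given $q\in\Sigma_\infty$. This gives $(x-q)\cdot\na u_\infty=\a u_\infty$. Comparing with $q=0$ proves \eqref{eqn: homog}.
\end{proof}

The next lemma, also proved in the Appendix, collects the consequences of flatness.

\begin{lemma}\label{lem: flat point}
Suppose that $p$ is a flat point of continuity. For $(q,r)$ near $(p,0)$, the following hold.
\begin{itemize}
\item[(a)] $|\{d<s\}\cap B_r(q)|\le Cr^n(s/r)^{2-\vep}$ for $s\le r$, where $\vep:=\min\{\a/4,1/2\}$. In particular, $\Sigma$ disconnects no open subset of $B_r(q)$.
\item[(b)] A single-valued solution of $\cL f=0$ in $B_r(q)\setminus\Sigma$ with $|f|\le C|u|$ extends to a smooth solution in $B_r(q)$.
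\item[(c)] Let $\Pi$ be a plane approximating $\Sigma$ in $B_{3r}(q)$. A loop in $B_r(q)\setminus\Sigma$, based at distance at least $r/2$ from $\Pi$, is homotopic in $B_{3r}(q)\setminus\Sigma$ to a power of a circle linking $\Pi$.
\end{itemize}
\end{lemma}

\section{A Higher Order Approximation Estimate}\label{sec: approx}

In Sections~\ref{sec: approx} through \ref{sec: flat}, $u$ is a stationary solution and $p=0\in\Sigma$ satisfies two hypotheses.
\begin{itemize}
\item[(H1)] $p$ is a flat point of continuity.
\item[(H2)] $\X$ has $\ell\ge2$ sheets and is connected over $B_r(q)\setminus\Sigma$ for $(q,r)$ near $(p,0)$. The average of $u$ over each fiber is zero.
\end{itemize}
By Lemma~\ref{lem: flat point}(a), these hypotheses are unaffected by linear changes of variables. Our goal is the following theorem.

\begin{theorem}\label{thm: local}
Under {\rm (H1)} and {\rm (H2)}, $\Sigma$ is a smooth submanifold of dimension $n-2$ near $p$. The frequency is constant on it, with value $\a\in\frac1\ell\N\setminus\N$.
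\end{theorem}

We first identify the blowups. Let $\Y$ be the $\ell$-fold covering of $\R^n\setminus L$ on which $z^{1/\ell}$ is defined. By flatness, $\Sigma_\infty\subset L$ in suitable coordinates. By (H2) and Lemma~\ref{lem: flat point}(c), a circle linking $L$ permutes the $\ell$ sheets cyclically. So the limit covering is $\Y$, and $\Sigma_\infty=L$, since otherwise the circle could be contracted through a hole. By \eqref{eqn: homog}, $u_\infty=t^\a f(\phi)$ with $f''=-\a^2f$. As $u_\infty$ has zero average and $\sup_{B_1}|u_\infty|=1$,
\begin{equation}\label{eqn: cylinder}
u_\infty=\Phi_0:=\RE(cz^\a),\qquad\a\in\tfrac1\ell\N\setminus\N,\qquad c\in\C^K,\quad1\le|c|^2\le2.
\end{equation}

Set
\[
\B:=\{\b\in\tfrac1\ell\N\setminus\N:\a\le\b<\a+1\},\qquad\theta:=1-\tfrac1{2\ell}.
\]
Then $\theta>\b-\a$ for all $\b\in\B$, and $\theta>1-\a$.

\begin{definition}
A {\it model of order $k\ge0$} is a function
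\[
\Phi[P]:=\RE\sum_{\b\in\B}A_\b(x)\,w^\b,\qquad w:=y+\bar y\,\mu(x',\bar y),\qquad y:=z-\g(x').
\]
Here $P=(\g,\mu,(A_\b))$, where $\g$ and $\mu$ are scalar polynomials of degree at most $k+1$ and $k$, and the $A_\b$ are $\C^K$-valued polynomials of degree at most $k$. The {\it axis} of the model is the graph of $\g$.
\end{definition}

The class of models is invariant under translations, dilations, and multiplication by real constants. These operations act affinely on $P$. When $k=0$, the function $w$ is affine. A model of order zero can therefore be rewritten in any coordinates with nearly the same plane $L$, after multiplying $w$ by a constant and possibly conjugating.

Let $P_0$ be the parameter of $\Phi_0$. The differential of $P\mapsto\Phi[P]$ at $P_0$ is
\begin{equation}\label{eqn: differential}
d\Phi(\dot P)=\RE\Big(\a c\,\big(\bar z\dot\mu(x',\bar z)-\dot\g(x')\big)z^{\a-1}+\sum_\b\dot A_\b z^\b\Big).
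\end{equation}
The functions $(x')^\kappa z^b\bar z^l$ with $b\notin\Z$ and $l\in\Z$, together with their conjugates, are linearly independent on every open subset of $\Y$. Hence $d\Phi$ is injective on every such set. Define
\[
\T:=\Big\{\RE\Big(sc\,z^{\a-1}+\sum_\b C_\b z^\b\Big):s\text{ a scalar polynomial},\ C_\b\text{ polynomials}\Big\}.
\]
The image of $d\Phi$ is the subspace $\T_k\subset\T$ spanned by the homogeneous elements of degree less than $\a+k+1$.

Next we define the distance from $u$ to the models. Let
\[
\Omega(q,\rho):=\{x\in B_\rho(q):d(x)>\rho/4\}.
\]
Take $(q,\rho)$ near $(p,0)$, and rescale so that $(q,\rho)=(0,1)$ and $S(0,1)=1$. Let $\tau>0$ be small, and take coordinates in which $\Sigma\cap B_1\subset\{|z|\le\tau\}$. Over $B_1\cap\{|z|>1/8\}$, which contains $\Omega(0,1)$, we identify $\X$ with $\Y$. A model is {\it admissible} if $\|\g\|+\|\mu\|\le\tau$, in a fixed norm. It then defines a function on this part of $\Y$, through $w^\b=z^\b(w/z)^\b$. A different identification only multiplies the $A_\b$ by roots of unity. Set
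\[
E_k(q,\rho):=\min_{\Phi\text{ admissible}}\ \sup_{\Omega(0,1)}|u-\Phi|,
\]
and call a minimizer {\it optimal}.

When $k=0$, we also minimize over the coordinates. When $k\ge1$, we use the fixed coordinates of Proposition~\ref{prop: C1} below, in which $\Sigma$ is a $C^1$ graph tangent to $L$ at $p$. That proposition relies only on the case $k=0$.

\begin{lemma}\label{lem: compare}
If $\tau$ is small, the following hold.
\begin{itemize}
\item[(a)] Let $u_j\to\Phi_0$ be a blowup sequence, let $q_j\in\Sigma_j$ converge, and let $\rho>0$. Then $E_k^j(q_j,\rho)\to0$, and the parameters of the optimal models at $(q_j,\rho)$ converge to $P_0$.
\item[(b)] Let $(q,\rho)$ be near $(p,0)$, $\tilde q\in\Sigma$, $|\tilde q-q|\le\rho/4$, and $\rho/2\le\tilde\rho\le\rho$. Write the optimal models at $(q,\rho)$ and $(\tilde q,\tilde\rho)$ in the same coordinates, with $\Sigma\cap B_\rho(q)$ within $o(\rho)$ of $q+L$. After rescaling at $(q,\rho)$, their parameters differ by at most $CE$, where $E:=E_k(q,\rho)+E_k(\tilde q,\tilde\rho)$. In particular, in the original variables,
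\begin{equation}\label{eqn: compare}
\sup_{B_\rho(q)}\Big(\frac{|\g-\tilde\g|}\rho+\sum_\b\frac{\rho^\b|A_\b-\tilde A_\b|}{S(q,\rho)}\Big)\le CE.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Let $W$ be a ball of radius $1/10$ in $B_1\cap\{|z|>1/4\}$. Since $d\Phi$ is injective, uniformly in $c$, there is $\tau_0>0$ such that
\begin{equation}\label{eqn: bilip}
\|P-\tilde P\|\le C\sup_W|\Phi[P]-\Phi[\tilde P]|\qquad\text{if}\quad\|P-P_0\|,\ \|\tilde P-P_0\|\le\tau_0.
\end{equation}
In (a), we may rescale so that $(q_j,\rho)=(0,1)$. Using $\Phi_0$ as a competitor shows that $E^j_k\to0$. In the limit coordinates, an optimal model has $\|\g\|+\|\mu\|\le C\tau$. Since $\Phi[P]$ is linear in $(A_\b)$ and close to $\Phi_0$ on $W$, it follows that $\|P-P_0\|\le C\tau$. We fix $\tau$ with $C\tau<\tau_0$, and \eqref{eqn: bilip} gives (a).

In (b), both rescaled parameters are close to the same $P_0$, by (a). The rescaled set $\Omega(q,\rho)\cap\Omega(\tilde q,\tilde\rho)$ contains a ball $W$ as above, so \eqref{eqn: bilip} applies again.
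\end{proof}

We can now state the main estimate.

\begin{proposition}\label{prop: decay}
For every $k\ge0$, there exists $\delta>0$ such that
\[
E_k(q,\rho)\le(\rho/\delta)^{k+\theta}\qquad\forall q\in\Sigma\cap B_\delta,\ 0<\rho\le\delta.
\]
\end{proposition}

Its proof rests on a result for the flat problem, which we prove in Section~\ref{sec: flat}. For $q\in L$, let $\A(q,\rho):=B_\rho(q)\cap\{|z|>\rho/4\}$. A function on $\Y$ with zero average has a Fourier expansion
\[
v=\RE\sum_{\nu\in\frac1\ell\N\setminus\N}v_\nu(x',t)e^{i\nu\phi}.
\]

\begin{proposition}\label{prop: flat}
Let $v:\Y\to\R^K$ be smooth with zero average. Assume that
\begin{equation}\label{eqn: flat eq}
\Delta v=\RE\Big(sc\,z^{\a-2}+\sum_\b C_\b z^{\b-1}\Big)
\end{equation}
for a scalar polynomial $s$ and polynomials $C_\b$. Assume also that, for all $q\in L$ and $\rho>0$, there is $\Psi_{q,\rho}\in\T_k$ with
\begin{equation}\label{eqn: flat approx}
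|v-\Psi_{q,\rho}|\le C\rho^\a(1+\rho)^{k+\theta}\quad\text{in }\A(q,\rho).
\end{equation}
\begin{itemize}
\item[(a)] If $\a<1$, let $\nu:=1-\a$ and $h:=t^\nu v_\nu$. Then $h$ is continuous up to $t=0$. In the sense of distributions in $x'$, the limit $\D v:=\lim_{t\to0}t^{1-2\nu}\pa_th$ exists, and
\begin{equation}\label{eqn: h expansion}
h(\cdot,t)=h(\cdot,0)+\frac{t^{2\nu}}{2\nu}\D v+o(t^{2\nu}).
\end{equation}
\item[(b)] If $\a>\frac12$, or if $\a\le\frac12$ and $c\cdot\D v$ is a polynomial, then $v\in\T_k$.
\end{itemize}
\end{proposition}

The next lemma reduces Proposition~\ref{prop: decay} to checking the condition on $c\cdot\D v$. Set $\sigma:=0$ if $k=0$, and $\sigma:=\theta$ if $k\ge1$.

\begin{lemma}\label{lem: reduction}
Suppose that Proposition~\ref{prop: decay} fails for some $k$. Then there is a blowup sequence $u_j\to\Phi_0$ such that $E_j:=E^j_k(0,1)\to0$, $r_j^{k+1}=o(E_j)$, and, for every $R$ and all large $j$,
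\begin{equation}\label{eqn: maximal}
E_k^j(q,\rho)\le3E_j\,\rho^\sigma(1+\rho)^{k+\theta-\sigma}\qquad\forall q\in\Sigma_j\cap B_R,\ 0<\rho\le R.
\end{equation}
If $\Phi[P_j]$ is optimal at $(0,1)$, then $v_j:=(u_j-\Phi[P_j])/E_j$ converges in $C^1_{\rm loc}(\Y)$ to a function $v$ that satisfies the assumptions of Proposition~\ref{prop: flat}, and $v\notin\T_k$.
\end{lemma}

\begin{proof}
{\it Step 1: Choice of the sequence.} Let $\delta_j\to0$, and set
\[
l_j(q):=2\delta_j-|q|,\qquad\omega_j(\lambda):=\lambda^\sigma(\lambda+\vep_j)^{k+\theta-\sigma},\qquad\Lambda_j:=\sup\frac{E_k(q,\rho)}{\omega_j(\rho/l_j(q))}.
\]
The supremum is over $q\in\Sigma\cap B_{2\delta_j}$ and $0<\rho\le l_j(q)$. It is finite for every $\vep_j>0$, since $E_0\le1$, while $E_k\le C\rho^\theta$ for $k\ge1$ by Proposition~\ref{prop: C1}. As the estimate fails with $\delta=\delta_j$, we can choose $\vep_j$ so that $\Lambda_j\ge1$.

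Choose $(p_j,r_j)$ where the quotient is at least $\Lambda_j/2$, and let $\lambda_j:=r_j/l_j(p_j)\ge r_j$. Then $E_j\ge\frac12\lambda_j^{k+\theta}$, and $E_j\to0$ by Lemma~\ref{lem: compare}(a). So $\lambda_j\to0$ and $r_j^{k+1}=o(E_j)$. Finally, $l_j/l_j(p_j)\to1$ on $B_{Rr_j}(p_j)$, which gives \eqref{eqn: maximal}.

\smallskip
{\it Step 2: Bounds.} Given $q\in L$ and $\rho>0$, choose $q_j\in\Sigma_j$ with $q_j\to q$, and let $\Phi[P_j^{q,\rho}]$ be optimal at $(q_j,\rho)$. On compact subsets of $\A(q,\rho)$, for large $j$,
\[
|u_j-\Phi[P^{q,\rho}_j]|\le4E_j\,\rho^{\a+\sigma}(1+\rho)^{k+\theta-\sigma}.
\]
All these parameters converge to $P_0$. So the difference of two of the models is $d\Phi$ of the difference of their parameters, up to a relative error $o(1)$ on compact subsets of $\Y$.

Any set $\A(q,\rho)$ can be joined to $\A(0,1)$ by a finite chain of overlapping sets of the same kind. The injectivity of $d\Phi$ then gives $P_j^{q,\rho}-P_j=O(E_j)$. Thus $v_j$ is locally bounded. If $v$ is a limit of $v_j$ and $\dot P^{q,\rho}$ is a limit of $(P_j^{q,\rho}-P_j)/E_j$,\begin{equation}\label{eqn: limit approx}
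|v-d\Phi(\dot P^{q,\rho})|\le4\rho^{\a+\sigma}(1+\rho)^{k+\theta-\sigma}\quad\text{in }\A(q,\rho).
\end{equation}
This gives \eqref{eqn: flat approx}.

\smallskip
{\it Step 3: The equation.} The coefficients of the rescaled operator $\cL_j$ differ from their Taylor polynomials of degree $k$ by $O(r_j^{k+1})=o(E_j)$. Hence, locally in $\Y$,
\[
\cL_jv_j=-\frac1{E_j}\RE\sum_\b B_{j,\b}\,w_j^{\b-2}+o(1),\qquad B_{j,\b}=\b(\b-1)s_jA_{j,\b}+w_jC_{j,\b}.
\]
Here $s_j$ and $C_{j,\b}$ are polynomials of bounded degree. The polynomial $s_j$ is scalar: it is $g_j(dw_j,dw_j)$, with $g_j^{-1}$ replaced by its Taylor polynomial.

The polynomials $B_{j,\b}/E_j$ are bounded. Otherwise, we could divide by the largest of their norms and pass to the limit in distributions. This would give $\RE\sum B_\b z^{\b-2}=0$ with some $B_\b\ne0$, contrary to linear independence. So $B_{j,\b}/E_j\to B_\b$, and elliptic estimates give $v_j\to v$ in $C^1_{\rm loc}$.

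Regard $x'$, $z$, and $\bar z$ as independent complex variables. Each point of $\{z=0\}$ is a limit of zeros of $w_j$, and at these zeros $B_{j,\b}=\b(\b-1)s_jA_{j,\b}$. We know that $A_{j,\a}\to c\neq0$ and that $A_{j,\b}\to0$ for $\b\ne\a$. So $s_j/E_j$ is bounded along these zeros. Therefore, on $\{z=0\}$, $B_\a$ is parallel to $c$ and the other $B_\b$ vanish. This is \eqref{eqn: flat eq}.

\smallskip
{\it Step 4: Nontriviality.} Suppose that $v=d\Phi(\dot P)$. Then $\Phi[P_j+E_j\dot P]$ is admissible for large $j$, and it differs from $u_j$ by $o(E_j)$ on $\Omega_j(0,1)$. This contradicts the definition of $E_j$.
\end{proof}

\section{The Low Regularity Case: $k=0$}\label{sec: low}

In this section, we prove Proposition~\ref{prop: decay} for $k=0$ and deduce that $\Sigma$ is of class $C^{1,\theta}$. Stationarity enters through the next lemma. Fix a smooth function $\chi$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$, and let $\chi_s:=\chi(|z|/s)$.

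\begin{lemma}\label{lem: flux}
Let $u_j\to\Phi_0$ be a blowup sequence, and let $\vep_j\to0$ with $r_j=o(\vep_j)$. Assume that, for every $R$ and all large $j$, we have $E_0^j(q,\rho)\le C_R\vep_j$ for $q\in\Sigma_j\cap B_R$ and $\rho\le R$. Use affine coordinates $(x',z)$ that are orthonormal for $g_j(0)$, converge to those of $\Phi_0$, and are such that $\{z=0\}$ is $C\vep_j$-close to the axis of the optimal model at $(0,1)$. Then, for $\zeta\in C_c^\infty(\R^{n-2})$ and $0<s\le1$,
\[
\limsup_{j\to\infty}\frac1{\vep_j}\Big|\int\zeta(x')\,(\pa_zu_j\cdot\pa_zu_j)\,\pa_{\bar z}\chi_s\,dx\Big|\le C_\zeta s^{\a}
\qquad\text{if }\a\le\tfrac12.
\]
\end{lemma}

\begin{proof}
We first bound the tangential derivatives. Let $x$ lie in a fixed ball, with $d=d_j(x)\le2$, and let $q\in\Sigma_j$ be a nearest point. By \eqref{eqn: growth}, $S_j(q,2d)\le Cd^{3\a/4}$.

The optimal model at $(q,2d)$ is invariant in each unit direction $e$ of its axis. So, for $|\lambda|\le d/8$, the difference $u_j(\cdot+\lambda e)-u_j$ is $O(\vep_jd^{3\a/4})$ in $B_{d/8}(x)$. It solves the equation up to a relative error $O(r_j)$, so its gradient at $x$ is $O(\vep_jd^{3\a/4-1})$. Averaging in $\lambda$, we obtain $|\pa_eu_j(x)|\le C\vep_jd^{3\a/4-1}$.

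By Lemma~\ref{lem: compare}(b), applied along dyadic scales, this axis makes an angle of at most $C\vep_j(1+|\log d|)$ with $\{z=0\}$. Hence
\[
|\na_{x'}u_j|\le C\vep_j(1+|\log d|)d^{3\a/4-1},\qquad|\na u_j|\le Cd^{3\a/4-1}.
\]
Summing over dyadic values of $d$ and using Lemma~\ref{lem: flat point}(a), we find that
\begin{equation}\label{eqn: tangential}
\int|\na\zeta|\,\chi_s\,|\na_{x'}u_j|\,|\na u_j|\le C_\zeta\vep_js^\a
\end{equation}
for large $j$.

Now test Definition~\ref{def: stat}(ii) with the field $\zeta\chi_s(e_{n-1}-ie_n)$. Freezing the metric and dropping the right-hand side costs $O(r_j)$. The terms containing $\na\zeta$ are controlled by \eqref{eqn: tangential}. The terms containing $\na\chi_s$ add up to $8\zeta(\pa_zu_j\cdot\pa_zu_j)\pa_{\bar z}\chi_s$, plus a multiple of $|\na_{x'}u_j|^2$. The latter is $O(\vep_j^2)$ on the support of $\zeta\na\chi_s$. This proves the lemma.
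\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: decay} for $k=0$]
Suppose that the estimate fails, and let $v$ be given by Lemma~\ref{lem: reduction}. By Proposition~\ref{prop: flat}, it suffices to show that $c\cdot\D v$ is constant when $\a\le\frac12$.

Apply Lemma~\ref{lem: flux} with $\vep_j=E_j$, with $\{z=0\}$ equal to the axis of $\Phi[P_j]$, and with $\int\zeta=0$. Since $\Phi[P_j]$ does not depend on $x'$, the integral in the lemma vanishes when $u_j$ is replaced by $\Phi[P_j]$. Subtracting and letting $j\to\infty$,
\[
\Big|\int\zeta\,(\pa_z\Phi_0\cdot\pa_zv)\,\pa_{\bar z}\chi_s\,dx\Big|\le C_\zeta s^\a.
\]
We have $\pa_z\Phi_0=\frac\a2cz^{\a-1}$ and $\pa_{\bar z}\chi_s=\frac12e^{i\phi}\pa_t\chi_s$. So only the mode $e^{i\nu\phi}$ of $v$ with $\nu=1-\a$ contributes. For this mode,
\[
\pa_z(v_\nu e^{i\nu\phi})=\tfrac12e^{-i\a\phi}\,t^{-\nu}\pa_th.
\]
Thus the integral is a nonzero multiple of
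\[
\iint\zeta\,(c\cdot t^{1-2\nu}\pa_th)\,\pa_t\chi_s\,dt\,dx',
\]
which converges to $-\langle c\cdot\D v,\zeta\rangle$ as $s\to0$. So $c\cdot\D v$ annihilates every $\zeta$ with mean zero, and it is constant.
\end{proof}

For $a=(a_\b)_{\b\in\B}$, define
\[
\Res(a):=\sum_{\b+\b'=1}\b\b'\,a_\b\cdot a_{\b'}.
\]
If $\Phi=\RE\sum a_\b z^\b$, then the fiber average of $\pa_z\Phi\cdot\pa_z\Phi$ is $\frac1{4z}\Res(a)$ plus a polynomial in $z$.

\begin{proposition}\label{prop: C1}
In suitable orthonormal coordinates, $\Sigma$ is, near $p=0$, the graph $z=\g_*(x')$ of a $C^{1,\theta}$ function with $\na\g_*(0)=0$. For each $q\in\Sigma$ near $p$, there is a model $\Phi_q=\RE\sum a_\b(q)w_q^\b$ of order zero, with axis through $q$, such that, for small $\rho$,
\begin{equation}\label{eqn: expansion}
C^{-1}\rho^\a\le S(q,\rho)\le C\rho^\a,\qquad|u-\Phi_q|\le C\rho^{\a+\theta}\quad\text{in }\Omega(q,\rho).
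\end{equation}
If $\a\le\frac12$, then $\Res(a(q))=0$.
\end{proposition}

\begin{proof}
{\it Step 1: The graph.} Let $\Pi_{q,\rho}$ be the axis of the optimal model of order zero at $(q,\rho)$. By Lemma~\ref{lem: compare} and the case $k=0$ of Proposition~\ref{prop: decay}, $\dist(q,\Pi_{q,\rho})=o(\rho)$, and $\Pi_{q,\rho}$ and $\Pi_{q,\rho/2}$ are within $C\rho^{1+\theta}$ of each other in $B_\rho(q)$. So the planes converge, as $\rho\to0$, to a plane $\Pi_q\ni q$.

Comparing the models at $q$ and $\tilde q\in\Sigma$ at the scale $4|q-\tilde q|$ gives
\[
\dist(\tilde q,\Pi_q)\le C|q-\tilde q|^{1+\theta},\qquad\angle(\Pi_q,\Pi_{\tilde q})\le C|q-\tilde q|^\theta.
\]
Take $L=\Pi_p$. Then $\Sigma$ is a graph over a closed subset of $L$ near $p$. This subset is a neighborhood of $p$. Indeed, suppose that points outside it accumulate at $p$. Blow up at the nearest points of the graph, at the scale of the distance. The limit has $\Sigma_\infty\ne L$, which we have excluded. So $\g_*$ is defined near $0$ and is of class $C^{1,\theta}$.

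\smallskip
{\it Step 2: The expansion.} Identify $\X$ with the covering on which $(z-\g_*(x'))^{1/\ell}$ is defined, and write all the optimal models in the coordinates of Step 1. By Lemma~\ref{lem: compare}(a), $S(q,\rho)$ is comparable to $\rho^\a|A_\a|$. By \eqref{eqn: compare}, $|A_\a|$ changes by a factor $1+O(\rho^\theta)$ when $\rho$ is halved. This gives the first part of \eqref{eqn: expansion}.

Lemma~\ref{lem: compare}(b) now shows that $\g(q')$, $\na\g$, $\mu$, and $A_\b$ converge as $\rho\to0$. The rates are $\rho^{1+\theta}$, $\rho^\theta$, $\rho^\theta$, and $\rho^{\theta+\a-\b}$ respectively. The limit defines $\Phi_q$ and gives the second part of \eqref{eqn: expansion}.

\smallskip
{\it Step 3: The residue.} By Steps 1 and 2, every $q\in\Sigma$ near $p$ satisfies (H1) and (H2). The function $\Phi_q$ is determined by \eqref{eqn: expansion}, since its homogeneous parts have degree less than $\a+\theta$. Its leading part is harmonic for $g(q)$, so $g(q)(dw_q,dw_q)=0$. This determines $w_q$ up to a constant factor and conjugation, and neither affects the vanishing of $\Res$. So it is enough to treat $q=p$, where $w_p=z$.

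Apply Lemma~\ref{lem: flux} with $p_j=p$, $\vep_j=r_j^\theta$, $s=1$, and a function $\zeta$ with small support and $\int\zeta\ne0$. Since $\Phi_p$ is harmonic, \eqref{eqn: expansion} and interior estimates allow us to replace $u_j$ by the rescaling of $\Phi_p$, with an error $O(\vep_j)$. The integral then becomes a nonzero multiple of $r_jS(p,r_j)^{-2}\Res(a(p))$. Hence
\[
|\Res(a(p))|\le Cr_j^{\theta+2\a-1}\to0.\qedhere
\]
\end{proof}

\section{The Higher Order Case: $k\ge1$}\label{sec: high}

We now use the coordinates of Proposition~\ref{prop: C1}. The proof of Lemma~\ref{lem: flux} relied on the translation invariance of the models, which is lost when $k\ge1$. In its place, we linearize the identity $\Res(a(q))=0$.

\begin{proof}[Proof of Proposition~\ref{prop: decay} for $k\ge1$]
Suppose that the estimate fails, and use the notation of Lemma~\ref{lem: reduction} and its proof. As before, it suffices to show that $c\cdot\D v$ is a polynomial when $\a\le\frac12$. Fix $q=(q',0)\in L$, and let $q_j$ be the point of $\Sigma_j$ above $q'$. Below, $\rho\le1$ is dyadic, and the constants are locally uniform in $q$.

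\smallskip
{\it Step 1: The expansion of $v$.} Since $\sigma=\theta$, \eqref{eqn: limit approx} shows that $d\Phi(\dot P^{q,\rho}-\dot P^{q,\rho/2})$ is $O(\rho^{\a+\theta})$ on $\A(q,\rho)\cap\A(q,\rho/2)$. Expand this function around $q$. Its terms of degree $\kappa$ have coefficients $O(\rho^{\a+\theta-\kappa})$.

No degree lies in $[\a+\theta,\a+1)$. So the coefficients of $d\Phi(\dot P^{q,\rho})$ of degree less than $\a+1$ converge as $\rho\to0$. The remaining terms contribute $O(\rho^{\a+\theta})$ in $\A(q,\rho)$. Thus, for some scalars $\eta(q')$ and $m(q')$,
\[
v(q',z)=\RE\Big(c\,(\eta+m\bar z)z^{\a-1}+\sum_\b\dot a_\b(q')z^\b\Big)+O(t^{\a+\theta}),\qquad\dot a_\b(q'):=\lim_{\rho\to0}\dot A_\b^{q,\rho}(q).
\]
With $\nu=1-\a$, it follows that $h=\overline{c\eta}+t^{2\nu}\dot a_{1-\a}+O(t^{1+\theta})$. Since $1+\theta>2\nu$, \eqref{eqn: h expansion} yields
\begin{equation}\label{eqn: D is a}
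\D v=2\nu\,\dot a_{1-\a}.
\end{equation}

\smallskip
{\it Step 2: The coefficients of $u_j$.} Let $a_{j,\b}$ be the rescaled coefficients given by Proposition~\ref{prop: C1} at $q_j$, so that $\Res(a_j)=0$. Fix $j$ and let $\rho\to0$. After rescaling at $(q_j,\rho)$, the optimal model of order $k$ and $\Phi_{q_j}$ are both within $O(\rho^\theta)$ of $u_j$. By \eqref{eqn: bilip}, it follows that $A^{q,\rho}_{j,\b}(q_j)\to a_{j,\b}$ and $\g_j^{q,\rho}(q')\to z(q_j)$.

Summing \eqref{eqn: compare} over dyadic scales, and using \eqref{eqn: maximal} and \eqref{eqn: expansion}, we obtain
\[
|a_{j,\b}-A_{j,\b}^{q,\rho}(q_j)|\le CE_j\rho^{\theta+\a-\b},\qquad|z(q_j)-\g_j^{q,\rho}(q')|\le CE_j\rho^{1+\theta},
\]
with $C$ independent of $j$. Let first $j\to\infty$ and then $\rho\to0$. We find that
\begin{equation}\label{eqn: coefficients}
a_{j,\b}=A_{j,\b}(q_j)+E_j\big(\dot a_\b(q')+o(1)\big),\qquad z(q_j)=\g_j(q')+O(E_j).
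\end{equation}

\smallskip
{\it Step 3: Linearization of the residue.} The function
\[
R_j(x'):=\Res\big(A_j(x',\g_j(x'))\big)
\]
is a polynomial of bounded degree. Since $\na A_{j,\b}\to0$, the second part of \eqref{eqn: coefficients} gives $\Res(A_j(q_j))=R_j(q')+o(E_j)$.

The differential of $\Res$ at the point with $a_\a=c$ and all other entries zero is $\dot a\mapsto2\a(1-\a)\,c\cdot\dot a_{1-\a}$. So $\Res(a_j)=0$ and the first part of \eqref{eqn: coefficients} imply that
\[
R_j(q')/E_j+2\a(1-\a)\,c\cdot\dot a_{1-\a}(q')\to0.
\]
In particular, $R_j/E_j$ is bounded at every point, so a subsequence converges to a polynomial $R_\infty$. By \eqref{eqn: D is a}, $c\cdot\D v=-R_\infty/\a$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: local}]
By \eqref{eqn: cylinder} and \eqref{eqn: expansion}, the frequency is equal to $\a\in\frac1\ell\N\setminus\N$ on $\Sigma$ near $p$. Fix $k\ge1$, and let $\g^{q,\rho}$ be the polynomial defining the axis of the optimal model at $(q,\rho)$. Summing \eqref{eqn: compare} over dyadic scales and using Proposition~\ref{prop: decay},
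\[
|\g_*(q')-\g^{q,\rho}(q')|\le C\rho^{k+1+\theta}.
\]
Apply this at each $\tilde q\in\Sigma\cap B_{\rho/4}(q)$, and use \eqref{eqn: compare} once more. We obtain
\[
|\g_*(x')-\g^{q,\rho}(x')|\le C\rho^{k+1+\theta}\qquad\text{for }|x'-q'|\le\rho/8.
\]
By Campanato's characterization of H\"older spaces, $\g_*\in C^{k+1,\theta}$ near $p$.

This neighborhood may depend on $k$. However, (H1) and (H2) hold at every point of $\Sigma$ in a fixed neighborhood of $p$, by Proposition~\ref{prop: C1}. So the argument applies at each of these points, and $\Sigma$ is smooth there.
\end{proof}

\section{Proof of Proposition~\ref{prop: flat}}\label{sec: flat}

We determine the behavior of $v$ near $L$, remove the right-hand side, and then expand in homogeneous solutions.

\begin{proof}[Proof of Proposition~\ref{prop: flat}]
{\it Step 1: Behavior near $L$.} Write
\[
\Psi_{q,\rho}-\Psi_{q,\rho/2}=\RE\Big(sc\,z^{\a-1}+\sum_\b C_\b z^\b\Big),\qquad s=s(x',\bar z).
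\]
By \eqref{eqn: flat approx} and the equivalence of norms on $\T_k$,
\[
\sup_{B_\rho(q)}\Big(\rho^{-1}|s|+\sum_\b\rho^{\b-\a}|C_\b|\Big)\le C(1+\rho)^{k+\theta}.
\]
The same estimate holds for $\Psi_{q,\rho}-\Psi_{\tilde q,\rho}$ if $|q-\tilde q|\le\rho/4$. Chaining from $(0,1)$ through a large scale shows that the coefficients of $\Psi_{q,\rho}$ grow at most polynomially in $|q|+\rho$ for $\rho\ge1$.

If $t\le\rho\le1$, the value of $\Psi_{q,\rho}-\Psi_{q,\rho/2}$ at $(q',z)$ is $\RE(s(q)cz^{\a-1})+O(t^\a)$, and $|s(q)|\le C\rho$. Summing over dyadic $\rho$, we find a function $\eta$ and a constant $M$ such that $|v|\le Ct^{\a-1}(1+|x|)^M$ and
\begin{equation}\label{eqn: boundary}
\big|v-\RE\big(c\,\eta(x')z^{\a-1}\big)\big|\le C(1+|x'|)^Mt^\a|\log t|\qquad\text{for }t\le\tfrac12.
\end{equation}
The function $\eta$ is continuous, being a locally uniform limit of continuous functions, and it has polynomial growth.

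\smallskip
{\it Step 2: Reduction to harmonic functions.} For $b\notin\Z$,
\[
\Delta\big((x')^\kappa z^b\bar z^{l+1}\big)=4b(l+1)(x')^\kappa z^{b-1}\bar z^l+\big(\Delta_{x'}(x')^\kappa\big)z^b\bar z^{l+1}.
\]
By induction on $|\kappa|$, every polynomial multiple of $z^{b-1}$ is the Laplacian of a polynomial multiple of $z^b$. So \eqref{eqn: flat eq} has a solution $\Psi\in\T$.

Each $\Psi\in\T$ satisfies the bounds of Step 1 for some $M$ and $\eta$. If $\a<1$, its function $h$ has the form $f_1+t^{2\nu}f_2$, with $f_1$ and $f_2$ polynomials in $(x',t^2)$. So (a) holds for $\Psi$, and $\D\Psi$ is a polynomial. Subtracting $\Psi$, we may assume in Steps 3 and 4 that $v$ is harmonic. Each mode then satisfies
\begin{equation}\label{eqn: mode}
\pa_t^2v_\nu+t^{-1}\pa_tv_\nu-\nu^2t^{-2}v_\nu+\Delta_{x'}v_\nu=0.
\end{equation}

If $\a<1$ and $\nu=1-\a$, then \eqref{eqn: boundary} gives $h=\overline{c\eta}+O(t|\log t|)$, and \eqref{eqn: mode} becomes
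\[
\pa_t(t^{1-2\nu}\pa_th)+t^{1-2\nu}\Delta_{x'}h=0.
\]
This is the equation $L_ah=0$ with $a=1-2\nu\in(-1,1)$. The weight is integrable at $t=0$, so (a) follows by integrating in $t$, in the sense of tempered distributions. If $\frac12<\a<1$, then $2\nu<1$, and \eqref{eqn: h expansion} forces $\D v=0$. So, under the assumptions of (b), $c\cdot\D v$ is a polynomial whenever $\a<1$.

\smallskip
{\it Step 3: Each mode is a polynomial in $x'$.} Take the Fourier transform of \eqref{eqn: mode} in $x'$. On $\{\xi\ne0\}$,
\[
\hat v_\nu=\mathsf a(\xi)K_\nu(|\xi|t)+\mathsf b(\xi)I_\nu(|\xi|t),
\]
where $K_\nu$ and $I_\nu$ are the modified Bessel functions and $\mathsf a,\mathsf b$ are distributions. The distribution $\mathsf b$ is a multiple of $t$ times the Wronskian of $\hat v_\nu$ and $K_\nu(|\xi|t)$. Letting $t\to\infty$ shows that $\mathsf b=0$, since $K_\nu$ decays exponentially while $v_\nu$ and $\pa_tv_\nu$ grow polynomially.

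As $t\to0$, $t^\nu\hat v_\nu$ converges to a nonzero multiple of $|\xi|^{-\nu}\mathsf a$. By \eqref{eqn: boundary}, $\mathsf a=0$ unless $\nu=1-\a$. In the remaining case, $0<\nu<1$, and
\[
K_\nu(\lambda)=\kappa_1\lambda^{-\nu}+\kappa_2\lambda^\nu+O(\lambda^{2-\nu}),\qquad\kappa_1\kappa_2\ne0.
\]
Therefore, on $\{\xi\ne0\}$,
\[
\kappa_1|\xi|^{-\nu}\mathsf a=\bar c\,\hat{\bar\eta},\qquad\widehat{\D v}=2\nu\,\frac{\kappa_2}{\kappa_1}\,|\xi|^{2\nu}\,\bar c\,\hat{\bar\eta}.
\]
This is the extension formula of \cite{CS}. Since $c\cdot\D v$ is a polynomial and $c\cdot\bar c>0$, we conclude again that $\mathsf a=0$. Hence every $v_\nu(\cdot,t)$ is a polynomial in $x'$, of degree at most $M$.

\smallskip
{\it Step 4: Homogeneous solutions.} Now \eqref{eqn: mode} is a triangular system of Euler equations for the coefficients of $v_\nu$. Since $\nu\notin\Z$, its solutions are
\[
v_\nu=t^\nu f^++t^{-\nu}f^-,\qquad f^\pm=\sum_{l\ge0}\kappa_l^\pm\,t^{2l}\Delta_{x'}^lf_0^\pm,
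\]
where $f_0^\pm=f_0^\pm(x')$ are polynomials and the $\kappa_l^\pm$ are real constants with $\kappa_0^\pm=1$. We read off $f^\pm_0$ from Steps 1 and 2.
\begin{itemize}
\item $f_0^-=0$, unless $\nu=1-\a$, in which case $f_0^-=\overline{c\eta}$.
\item If $\nu<\a$, then $f_0^+=0$, unless $\nu=\a-1$, in which case $f_0^+=c\eta$.
\item If $\nu>M+\a$, then $f_0^+=0$, by the growth of $v$.
\end{itemize}
So $v$ is a finite sum of terms $\RE(fz^\nu)$ with $\nu\ge\a$ and one term $\RE(sc\,z^{\a-1})$, where $f$ and $s$ are polynomials and $s$ is scalar. That is, $v\in\T$.

\smallskip
{\it Step 5: The degree.} Return to the original function $v$, which also lies in $\T$. Let $\kappa$ be the degree of its top homogeneous part, and suppose that $\kappa\ge\a+k+1$. By \eqref{eqn: flat approx}, $\rho^{-\kappa}\Psi_{0,\rho}(\rho\,\cdot)$ converges to this part on $\A(0,1)$ as $\rho\to\infty$. Since $\T_k$ is finite dimensional and invariant under dilations, the top part lies in $\T_k$, which is absurd. So $v\in\T_k$.
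\end{proof}

\section{Proof of Theorems~\ref{thm: main} and \ref{thm: spinor}}\label{sec: proofs}

It remains to arrange (H1) and (H2) on a dense subset of $\Sigma$. We use the following facts about Dir-minimizers, which are due to Almgren \cite{Alm}.
\begin{itemize}
\item[(D1)] Minimizers are locally H\"older continuous, with estimates in terms of the energy. Locally uniform limits of minimizers with locally bounded energies are minimizers \cite[Theorem 0.9 and Proposition 3.20]{DLS}.
\item[(D2)] The tensor $\sum_i(2\,du_i\otimes du_i-|\na u_i|^2I)$ is divergence free \cite[Proposition 3.1]{DLS}.
\item[(D3)] The average $\frac1Q\sum u_i$ is harmonic, and subtracting it from each sheet gives a minimizer \cite[Lemma 3.23]{DLS}.
\item[(D4)] On a connected domain, a minimizer with zero average is either identically $Q[\![0]\!]$ or equal to $Q[\![0]\!]$ on a set of dimension at most $n-2$ \cite[Proposition 3.22]{DLS}.
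\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
The set of points near which $\Sigma$ is a smooth $(n-2)$-dimensional submanifold is relatively open. We must show that it meets every ball $W$ that meets $\Sigma$. We argue by induction on $Q$. If $Q=1$, then $\Sigma$ is empty.

\smallskip
{\it Step 1: Reduction to a stationary solution.} Suppose that, at some $q\in\Sigma\cap W$, the $Q$ values of $u$ do not all coincide. By continuity, $u$ splits near $q$ into two minimizers with fewer values, and $\Sigma$ is the union of their branch sets $\Sigma_1$ and $\Sigma_2$. Either $\Sigma=\Sigma_2$ near $q$, or $\Sigma=\Sigma_1$ near some point of $\Sigma_1\setminus\Sigma_2$. In both cases the inductive hypothesis applies.

Otherwise, subtract the average, which does not change $\Sigma$. Then $u=Q[\![0]\!]$ on $\Sigma\cap W$. Let $\X$ be the set of germs of ordered harmonic selections $(u_1,\dots,u_Q)$ at points of $W\setminus\Sigma$. By analyticity, $\X$ is a covering, and the symmetric group acts transitively on its fibers. By (D1) and (D2), evaluation defines a stationary solution on $\X$ with values in $\R^{mQ}$. We still call it $u$.

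Every point of continuity is flat. Indeed, by (D1), each blowup limit is a nontrivial minimizer with zero average. It vanishes on $\Span\Sigma_\infty$ by Lemma~\ref{lem: blowup}, so this space has dimension at most $n-2$ by (D4).

\smallskip
{\it Step 2: Removal of the part that does not branch.} Let $W_0\subset W$ be a ball around a point of continuity, so small that Lemma~\ref{lem: flat point} holds in it. For a ball $B\subset W_0$ centered on $\Sigma$, the set $B\setminus\Sigma$ is connected. The components of $\X$ over it are permuted by the symmetric group, so they have a common degree $\ell(B)$.

Choose $B_*$ for which $\ell:=\ell(B_*)$ is smallest, and let $\X'$ be a component of $\X$ over $B_*\setminus\Sigma$. By minimality, $\X'$ is connected over $B\setminus\Sigma$ for every ball $B\subset B_*$ centered on $\Sigma$.

Let $\bar u$ be the average of $u$ over the fibers of $\X'$. By Lemma~\ref{lem: flat point}(b), $\bar u$ is harmonic in $B_*$. If $\ell=1$, then $\bar u$ is a harmonic selection of $u$ in $B_*$, which is impossible at a branch point. So $\ell\ge2$.

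The function $u':=u-\bar u$ on $\X'$ is nonzero, since distinct sheets are distinct germs, and it has zero average. Averaging over the fibers gives
\[
|u|^2=|\bar u|^2+|u'|^2,\qquad T(u)=T(\bar u)+T(u').
\]
As $\bar u$ is smooth and harmonic, $u'$ is a stationary solution. It satisfies (H2) at every point of $\Sigma\cap B_*$.

\smallskip
{\it Step 3: Conclusion.} Two residual subsets of $\Sigma\cap B_*$ intersect, so there is a point $p$ of continuity for both $u$ and $u'$. By Step 1, $p$ is flat. Hence $u'$ satisfies (H1) and (H2) at $p$, and Theorem~\ref{thm: local} shows that $\Sigma$ is smooth near $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: spinor}]
Work in a chart with an orthonormal frame, and let $\cL:=-D^2$. By unique continuation, the germs of smooth solutions representing $\psi$ form a double covering $\X$ of the complement of $\Sigma$. On it, $\psi$ has zero average.

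We check Definition~\ref{def: stat}(ii). Since $D^*D+\Delta_g$ has order at most one, there are smooth matrices $B^i$ and $B^0$ such that
\begin{equation}\label{eqn: weitz}
\int|D\varphi|^2=\int|\na\varphi|^2+\int\varphi\cdot(B^i\pa_i\varphi+B^0\varphi).
\end{equation}
This holds for every smooth two-valued section $\pm\varphi$ that is twisted by a real line bundle and has compact support where the bundle is defined.

Let $F_s$ be the flow of a compactly supported vector field $Y$, and let $\zeta$ be a cutoff equal to $1$ near the support of $Y$. Cutting off $\psi$ where $|\psi|\le\vep$ approximates it in $W^{1,2}_{\rm loc}$. Hence \eqref{eqn: weitz} holds for $\varphi=(\zeta\psi)\circ F_s$.

Since $D\psi=0$, the left-hand side of \eqref{eqn: weitz} is a constant plus $O(s^2)$. The derivative at $s=0$ of the first term on the right is $\int\langle T(\psi),\na Y\rangle$. For the truncations of $\psi$, one integration by parts bounds the derivative of the second term by $C\int|Y|(|\na\psi|^2+|\psi|^2)$. This bound passes to the limit because, after a change of variables, that derivative is continuous in $W^{1,2}$. So $\DIV_gT(\psi)$ is a function bounded by $C(|\na\psi|^2+|\psi|^2)$. It vanishes almost everywhere on $\Sigma$ and has its classical value elsewhere. Thus $\psi$ is a stationary solution.

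Let $p\in\Sigma$ be a point of continuity. Each blowup limit solves $\Gamma^i(p)\pa_iu_\infty=0$. If $\Span\Sigma_\infty$ had dimension at least $n-1$, then $u_\infty$ would locally depend on one variable. It would be locally constant by the equation, and so zero by \eqref{eqn: homog}. Hence $p$ is flat. If $\X$ were disconnected over $B_r(q)\setminus\Sigma$ for some $(q,r)$ near $(p,0)$, then Lemma~\ref{lem: flat point}(b) would give $q\notin\Sigma$. So (H1) and (H2) hold with $\ell=2$.

By Theorem~\ref{thm: local}, $\Sigma$ is smooth near $p$, and the frequency is a constant in $\{\frac12,\frac32,\dots\}$ there. So the points of continuity, which are dense, form a relatively open set. By density and upper semicontinuity, $N\ge\frac12$ on all of $\Sigma$. Upper semicontinuity then shows that every branch point of frequency $\frac12$ is a point of continuity.
\end{proof}

\section{Appendix}

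Here we supply the proofs of Lemmas~\ref{lem: freq} and \ref{lem: flat point}.

\begin{proof}[Proof of Lemma~\ref{lem: freq}]
Test the equation with a multiple of $u$ that is cut off where $|u|\le\vep$. The error is controlled by the integral of $|\na u|^2$ over $\{0<|u|<2\vep\}$, which tends to zero. Hence
\[
\tfrac12\Delta_g|u|^2=|\na u|^2+u\cdot\Delta_gu\quad\text{in }U,
\]
which gives the first assertion. Fix any center $q\in U$, and set
\[
G:=\int_{B_r}|\na u|^2,\qquad I:=G+\int_{B_r}u\cdot\Delta_gu,\qquad J:=\int_{\pa B_r}|\pa_ru|^2,\qquad F:=G+\frac Hr.
\]
For almost every $r$, we have $I=\int_{\pa B_r}u\cdot\pa_ru$ and
\[
H'=\frac{n-1}rH+2I+O(rH).
\]
This is the first part of \eqref{eqn: freq}.

The Poincar\'e inequality for $|u|$ gives $\int_{B_r}|u|^2\le Cr^2F$, and so $|I-G|\le CrF$. For small $r$, it follows that $F\le2(I+H/r)$. That is, $1\le rF/H\le2(1+N)$ wherever $H>0$.

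Testing Definition~\ref{def: stat}(ii) with radial fields gives
\[
G'=\frac{n-2}rG+2J+O(F).
\]
Therefore,
\[
\Big|\int_{\pa B_r}u\cdot\Delta_gu\Big|\le C\big(\sqrt{HG'}+H\big)\le C\big(\sqrt{HJ}+F\big).
\]
Let $Z:=J-I^2/H\ge0$. Then $\sqrt{HJ}\le|I|+\sqrt{HZ}$, and we obtain
\[
N'=\frac rH\Big(2Z+O\big(\sqrt{HZ}+F\big)\Big)\ge\frac{rZ}H-C(1+N).
\]
Since $r^2Z=\int_{\pa B_r}|r\pa_ru-Nu|^2$, this is the second part of \eqref{eqn: freq}, on any interval where $H>0$.

On such an interval, $N$ stays bounded as $r$ decreases, so $H$ cannot reach zero at a positive radius. Thus, if $H(q,r)=0$ for some small $r$, then $H$ vanishes at all larger radii up to a locally uniform one. The interior of $\{|u|=0\}$ is then nonempty. Applying the same observation at its points shows that it is closed in $U$. This contradicts $u\not\equiv0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem: flat point}]
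Suppose that $\Sigma$ lies within $\delta\rho$ of a plane in every ball of radius $\rho$ under consideration. Then its part in each such ball is covered by $C\delta^{2-n}$ balls of radius $\delta\rho$ centered on $\Sigma$. Iterating this, with $\delta$ small, gives the volume bound in (a). In particular, $\mathcal H^{n-1}(\Sigma\cap B_r(q))=0$, so $\Sigma$ does not disconnect.

For (b), cut off a test function at distance $s$ from $\Sigma$. By \eqref{eqn: growth} and (a), the error in the weak formulation is at most $Cs^{3\a/4-2}s^{2-\vep}$, which tends to zero.

For (c), normalize $r=1$ and assume that $\delta\le10^{-6}$. We use the following observation. Suppose that a part of $\Sigma$ lies within $\eta$ of an $(n-2)$-plane. Moving a point radially away from the plane increases its distance to every point of the plane. So its distance to this part of $\Sigma$ decreases by at most $2\eta$. Since the plane has codimension two, a path misses it after an arbitrarily small perturbation, and it can then be moved radially in a continuous way.

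Suppose that the loop lies in $\{d\ge s\}$, with $s\le10^{-3}$. Divide it into arcs of diameter at most $s$, with the base point among the endpoints. Move each endpoint at which $d<4s$ radially by $5s$, away from the plane that approximates $\Sigma$ in the ball of radius $100s$ around a nearest point of $\Sigma$. Insert these tracks into the loop, back and forth. The loop becomes a concatenation of paths of diameter at most $11s$ that lie in $\{d\ge s/2\}$ and have their endpoints in $\{d\ge4s\}$.

If one of these paths enters $\{d<2s\}$, move it radially by $3s$, away from the plane of a nearby ball of radius $100s$. By the observation, this homotopy avoids $\Sigma$. The new path and the tracks of its endpoints lie in $\{d\ge2s\}$. We have thus deformed the loop into $\{d\ge2s\}$, staying within $10s$ of the original loop and fixing the base point.

Repeating this, we deform the loop into $B_2(q)\cap\{d\ge10^{-3}\}$. A last radial motion, away from $\Pi$, takes it into
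\[
B_3(q)\cap\{\dist(\cdot,\Pi)>3\delta\}.
\]
This set is disjoint from $\Sigma$ and retracts onto a circle linking $\Pi$, which proves (c).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alm} F. J. Almgren, Jr., {\it Almgren's big regularity paper}, World Scientific, 2000.

\bibitem{CS} L. Caffarelli and L. Silvestre, {\it An extension problem related to the fractional Laplacian}, Comm. Partial Differential Equations 32 (2007).

\bibitem{DMSV} C. De Lellis, A. Marchese, E. Spadaro, and D. Valtorta, {\it Rectifiability and upper Minkowski bounds for singularities of harmonic $Q$-valued maps}, Comment. Math. Helv. 93 (2018).

\bibitem{DLS} C. De Lellis and E. Spadaro, {\it $Q$-valued functions revisited}, Mem. Amer. Math. Soc. 211 (2011), no. 991.

\bibitem{DS1} D. De Silva and O. Savin, {\it $C^\infty$ regularity of certain thin free boundaries}, Indiana Univ. Math. J. 64 (2015).

\bibitem{DS2} D. De Silva and O. Savin, {\it Boundary Harnack estimates in slit domains and applications to thin free boundary problems}, Rev. Mat. Iberoam. 32 (2016).

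\bibitem{GL} N. Garofalo and F.-H. Lin, {\it Unique continuation for elliptic operators: a geometric-variational approach}, Comm. Pure Appl. Math. 40 (1987).

\bibitem{JN} Y. Jhaveri and R. Neumayer, {\it Higher regularity of the free boundary in the obstacle problem for the fractional Laplacian}, Adv. Math. 311 (2017).

\bibitem{Kr} B. Krummel, {\it Constant frequency and the higher regularity of branch sets}, arXiv:1410.7339.

\bibitem{KW1} B. Krummel and N. Wickramasekera, {\it Fine properties of branch point singularities: two-valued harmonic functions}, arXiv:1311.0923.

\bibitem{KW2} B. Krummel and N. Wickramasekera, {\it Fine properties of branch point singularities: Dirichlet energy minimizing multi-valued functions}, arXiv:1711.06222.

\bibitem{KW3} B. Krummel and N. Wickramasekera, {\it Analysis of singularities of area-minimizing currents, Part III}, arXiv:2607.13356.

\bibitem{KW4} B. Krummel and N. Wickramasekera, {\it Analysis of singularities of area-minimizing currents, Part IV}, arXiv:2611.40208.

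\bibitem{LPZ} Y. Li, D. Parise, and Y. Zhang, {\it On the regularity of branching loci for $\Z_2$-harmonic spinors}, arXiv:2611.21174.

\bibitem{RS} X. Ros-Oton and J. Serra, {\it Boundary regularity for fully nonlinear integro-differential equations}, Duke Math. J. 165 (2016).

\bibitem{Si1} L. Simon, {\it Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993).

\bibitem{Si2} L. Simon, {\it Schauder estimates by scaling}, Calc. Var. Partial Differential Equations 5 (1997).

\bibitem{St} S. Stanbury, {\it Regularity of $Q$-valued $C^1$ harmonic functions with applications to stable minimal hypersurfaces}, arXiv:2611.14409.

\bibitem{Ta} C. H. Taubes, {\it The zero loci of $\Z/2$ harmonic spinors in dimension 2, 3 and 4}, arXiv:1407.6206.

\bibitem{Zh} B. Zhang, {\it Rectifiability and Minkowski bounds for the zero loci of $\Z/2$ harmonic spinors in dimension 4}, arXiv:1712.06254.

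\end{thebibliography}

\end{document}
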